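\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\perm}{{\boldsymbol\pi}}
\newcommand{\cM}{\mathbf c_{\mathrm M}}
\newcommand{\hh}{\mathfrak h}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{A Markov property characterizes the meandric permuton}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Uniform meandric permutations are conjectured to converge to the meandric permuton, which is built from two independent SLE$_8$ curves on a Liouville quantum gravity (LQG) sphere with $\gamma=\sqrt{(17-\sqrt{145})/3}$. This value of $\gamma$, and the associated enumeration exponent $(29+\sqrt{145})/12$, come from physics. We observe that uniform meandric permutations satisfy an exact Markov property, and we prove that the permuton of two independent SLE$_8$ curves on $\gamma$-LQG has this property if and only if $\gamma$ takes the predicted value. Hence the meandric permuton is the only permuton built from independent SLE curves on LQG which is both Markov and re-rooting invariant. When the total area is free, the Markov property also forces the predicted exponent. For every $\gamma$, we compute the failure of conditional independence exactly in terms of the Brownian loop measure.
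\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

A \textbf{meander} of size $n$ is a simple loop which crosses a line $2n$ times, up to homeomorphism. Number the crossings once along the line and once along the loop, starting from the leftmost. The two numberings differ by a \textbf{meandric permutation}.

Di Francesco, Golinelli and Guitter \cite{DGG} predicted that meanders are described by two-dimensional gravity with matter central charge $-4$, and hence that their number grows like $\rho^nn^{-\alpha_*}$. Borga, Gwynne and Sun \cite{BGS} turned this into a scaling limit conjecture, involving two SLE$_8$ curves on a $\gamma_*$-LQG sphere. Here
\[
\gamma_*=\sqrt{\tfrac13\big(17-\sqrt{145}\big)},\qquad \alpha_*=1+\frac4{\gamma_*^2}=\frac{29+\sqrt{145}}{12}.
\]

The parameter $\kappa=8$ has a mathematical explanation: meanders are invariant under re-rooting, and no other $\kappa$ is compatible with this \cite{BGS,BG}. No such explanation was available for $\gamma_*$. The authors of \cite{BGS} point out that they know no property which distinguishes it (Section 1.5.3), and they ask for an axiomatic characterization of the limit (Problem 7.1).

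We show that a spatial Markov property, which holds exactly for uniform meanders, distinguishes $\gamma_*$ and $\alpha_*$. We do not prove that meanders converge, and our characterization holds within the class of permutons built from independent SLE curves on LQG. Corollary~\ref{cor-meander} states what it gives for meanders themselves.

\subsection{Permutons built from two SLE$_8$ curves}

Let $\gamma\in(0,2)$ and $\cM(\gamma)=25-6(2/\gamma+\gamma/2)^2$, so that $\cM(\gamma_*)=-4$. Let $(\C,h,\infty)$ be a singly marked unit area $\gamma$-quantum sphere, with area measure $\mu_h$. Let $\eta_1,\eta_2$ be whole-plane space-filling SLE$_8$ curves, sampled independently of each other and of $h$, then parametrized by $\mu_h$-mass. Define a random probability measure on $[0,1]^2$ by
\[
\perm_\gamma([a,b]\times[c,d])=\mu_h\big(\eta_1([a,b])\cap\eta_2([c,d])\big).
\]
Its marginals are uniform, i.e., it is a \textbf{permuton}. The \textbf{meandric permuton} is $\perm_{\gamma_*}$.

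\subsection{The Markov property}

Given a permuton and a rectangle $R=[a,b]\times[c,d]\subset(0,1)^2$, let $\mathsf X,\mathsf Y,\mathsf Z$ be its restrictions to
\[
R,\qquad [0,1]\times[c,d]^{\mathrm c},\qquad [a,b]^{\mathrm c}\times[c,d],
\]
respectively. For a permutation $\sigma$, we define $\mathsf X,\mathsf Y,\mathsf Z$ in the same way, as subsets of its diagram $\{(i,\sigma(i))\}$.

\begin{prop}\label{prop-discrete}
Let $\sigma$ be a uniform meandric permutation of size $2n$, and let $1<a\le b\le2n$ and $1<c<d\le 2n$. On the event $\sigma([a,b])\subset(c,d)$, the sets $\mathsf X$ and $\mathsf Y$ are conditionally independent given $\mathsf Z$.
\end{prop}
\begin{proof}
Join $\sigma^{-1}(j)$ to $\sigma^{-1}(j+1)$, cyclically, by an arc above or below the line according to the parity of $j$. A permutation fixing $1$ is meandric exactly when no two arcs cross. The set $\mathsf Z$ determines the event in the statement, the rows used by $\mathsf X$, and the columns used by $\mathsf Y$. No arc joins $\mathsf X$ to $\mathsf Y$.

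An arc with both ends in $[a,b]$ crosses no arc incident to $\mathsf Y$. For an arc from $i\in[a,b]$ to a point of $\mathsf Z$, such crossings do not depend on $i$, and $\mathsf Z$ determines the other end and the side of the arc. So the non-crossing condition is a condition on $(\mathsf X,\mathsf Z)$ together with a condition on $(\mathsf Y,\mathsf Z)$. Given $\mathsf Z$, the pair $(\mathsf X,\mathsf Y)$ is therefore uniform on a product set.
\end{proof}

A \textbf{chain} is a finite sequence of points in the closed support of a permuton such that consecutive points share an abscissa or an ordinate. We call $R$ \textbf{shielded} if every chain which starts in $[a,b]\times[0,1]$ stays in $[0,1]\times(c,d)$. For the diagram of a permutation, this is the event in Proposition~\ref{prop-discrete}.

\begin{defn}
A random permuton is \textbf{Markov} if the following holds for Lebesgue-a.e.\ rectangle $R$ which is shielded with positive probability. Conditionally on $R$ being shielded, $\mathsf X$ and $\mathsf Y$ are independent given $\mathsf Z$.
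\end{defn}

\subsection{Main results}

\subsubsection{Characterization of the meandric permuton}

\begin{thm}\label{thm-main}
For $\gamma\in(0,2)$, the permuton $\perm_\gamma$ is Markov if and only if $\gamma=\gamma_*$.
\end{thm}

The construction of $\perm_\gamma$ makes sense for independent space-filling SLE curves with any parameters $\kappa_1,\kappa_2>4$. The resulting permuton is re-rooting invariant if and only if $\kappa_1=\kappa_2=8$, by \cite[Section 1.5.3]{BGS} and \cite[Corollary 1.6]{BG}. We obtain the following.

\begin{cor}
In this three-parameter family, the meandric permuton is the only permuton which is both re-rooting invariant and Markov.
\end{cor}

Both properties are stated without SLE or LQG, and both hold exactly for uniform meanders.

\subsubsection{The interaction formula and the meander exponent}\label{sec-exponent}

If the number of meanders grows like $\rho^nn^{-\alpha}$, then the rescaled size of a near-critical Boltzmann meander has density $A^{-\alpha}e^{-A}$. For $\alpha\in\mathbb R$, we accordingly sample an area $A$ from $A^{-\alpha}e^{-A}\,dA$, scale the surface to have area $A$, and sample $a<b$ and $c<d$ from Lebesgue measure on $[0,A]$. Let $\mathbf P_{\gamma,\alpha}$ be the resulting measure, restricted to the event
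\begin{equation}\label{eq-shield}
\eta_1([a,b])\subset\text{interior of }\eta_2([c,d]).
\end{equation}
By Lemma~\ref{lem-chain} below, this is the event that the rectangle is shielded.

Let $\Gamma_1$ and $\Gamma_2$ be the Jordan curves bounding the two sets in \eqref{eq-shield}. Let $D$ be the inside of $\Gamma_2$, let $E\ni\infty$ be the outside of $\Gamma_1$, and let $O=D\cap E$ be the annulus between them. We write $\cD,\cE,\cO$ for these three domains, each decorated by the field and by the two orders in which the curves visit its points, and viewed modulo conformal maps.

All three surfaces also carry $O$ and six marked points of $\partial O$. These are $\eta_1(a)$, $\eta_1(b)$, $\eta_2(c)$, $\eta_2(d)$, and the two points of $\Gamma_1$ where $\eta_1([0,a])$ meets $\eta_1([b,A])$. Conditioning on $\cO$ makes sense, since $\mathbf P_{\gamma,\alpha}$ is finite on each event $\{\mu_h(O)\ge\varepsilon\}$.

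\begin{thm}\label{thm-interaction}
Under $\mathbf P_{\gamma,\alpha}$, the conditional law of $(\cD,\cE)$ given $\cO$ is a product measure weighted by
\begin{equation}\label{eq-interaction}
A^{1+4/\gamma^2-\alpha}\,\exp\Big(\frac{\cM(\gamma)+4}{2}\,\Lambda^*(\Gamma_1,\Gamma_2)\Big),
\end{equation}
where $\Lambda^*(\Gamma_1,\Gamma_2)$ is the renormalized mass of Brownian loops which hit both curves. The surfaces $\cD$ and $\cE$ are conditionally independent given $\cO$ if and only if
\[
\gamma=\sqrt{\tfrac13\big(17-\sqrt{145}\big)}\qquad\text{and}\qquad\alpha=\frac{29+\sqrt{145}}{12}.
\]
\end{thm}

\subsubsection{Consequence for uniform meanders}

Conditional independence need not survive a weak limit, so a statement about meanders requires a hypothesis on conditional laws. Let $\sigma_n$ be a uniform meandric permutation of size $2n$. Let $\mathsf X_n,\mathsf Y_n,\mathsf Z_n$ be the three restrictions of its permuton, with $R$ rounded to the grid.

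\begin{cor}\label{cor-meander}
Suppose that $\sigma_n$ converges in law to $\perm_\gamma$ for some $\gamma\in(0,2)$. Suppose also that, for a.e.\ $R$ which is shielded with positive probability, there are $\mathsf Z_n$-measurable sub-events of the event of Proposition~\ref{prop-discrete} such that, conditionally on them,
\[
\big(\mathsf X_n,\mathsf Y_n,\mathsf Z_n,\operatorname{Law}(\mathsf X_n\mid\mathsf Z_n)\big)
\]
converges in law to the corresponding quadruple for $\perm_\gamma$ conditioned on $R$ being shielded. Then $\gamma=\gamma_*$.
\end{cor}
\begin{proof}
For bounded continuous $F$ and $G$, Proposition~\ref{prop-discrete} gives
\[
\mathbb E\big[F(\mathsf X_n)G(\mathsf Y_n,\mathsf Z_n)\big]=\mathbb E\big[\mathbb E[F(\mathsf X_n)\mid\mathsf Z_n]\,G(\mathsf Y_n,\mathsf Z_n)\big]
\]
under the conditioned law. This identity passes to the limit, so $\perm_\gamma$ is Markov.
\end{proof}

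\subsection{Earlier work and outline}

The principle that the central charges of gravity and matter must add up to $26$ goes back to Polyakov, David, and Distler and Kawai \cite{Pol,Dav,DK}. For one SLE curve with $\kappa\in\{\gamma^2,16/\gamma^2\}$, the corresponding Markov properties are the welding theorems of \cite{She,DMS,AHS}.

The work closest to ours is by Ang and Gwynne \cite{AG}, who followed a conjecture of Sheffield. They cut a quantum disk along an SLE curve with a mismatched parameter. When the total central charge is $26$, they prove that the pieces are conditionally independent given the values of certain auxiliary fields along the curve. They also discuss a Markov property of uniform meanders. The ``if'' parts of our theorems are in the same spirit, although we condition on no auxiliary field. As far as we know, the formula \eqref{eq-interaction} and the ``only if'' parts are new.

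The Gaussian computation in Section~\ref{sec-restriction} follows the approach to partition functions of Dub\'edat \cite{Dub}. Its identities between loop masses, determinants and Dirichlet energies are relatives of those in \cite{Wang,LM}.

In Section~\ref{sec-restriction} we prove a conformal restriction property, with central charge $-2$, for the boundary of a segment of space-filling SLE$_8$. In Section~\ref{sec-formula} we insert an SLE$_{\gamma^2}$ loop between $\Gamma_1$ and $\Gamma_2$, use the welding theorem for this loop, and remove the loop again. This gives \eqref{eq-interaction}. In Section~\ref{sec-nontrivial} we show that \eqref{eq-interaction} cannot be absorbed into the product measure, using a surgery and a reflection argument. Section~\ref{sec-permuton} translates the results from surfaces to permutons.

\section{Preliminaries}

\subsection{Brownian loops and SLE loops}

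Let $K_1,K_2$ be disjoint non-polar compact subsets of the sphere. Take the Brownian loop measure of the loops which hit both sets and avoid a disk of radius $r$, and subtract $\log\log(1/r)$. Field and Lawler \cite{FL} show that this has a finite, M\"obius invariant limit $\Lambda^*(K_1,K_2)$ as $r\to0$. If $K_2$ is enlarged, then $\Lambda^*$ increases by the mass of the loops which are newly counted.

Let $m$ be Zhan's SLE$_{\gamma^2}$ loop measure on the sphere. It is invariant under M\"obius maps and reflections. It gives positive mass to the loops which go around any given annulus. We use two results about it.

\begin{enumerate}[(L1)]
\item \emph{Restriction} \cite{Zhan}. The measures
\[
m^W(d\ell)=\mathbf 1_{\ell\subset W}\,e^{\frac{\cM(\gamma)}2\Lambda^*(\ell,W^{\mathrm c})}\,m(d\ell)
\]
are preserved by conformal maps between domains $W$, which need not be simply connected.
\item \emph{Welding} \cite[Theorem 1.1]{AHS}. Let $\mathrm{QS}$ be the infinite measure on $\gamma$-quantum spheres. Under $\mathrm{QS}\otimes m$, given the quantum length of the loop, its two sides are independent quantum disks, conformally welded by quantum length with a uniformly random rotation.
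\end{enumerate}

SLE$_{\gamma^2}$ is conformally removable, so the welded surface is determined by the pieces. If one point is marked according to $\mu_h$, the area under $\mathrm{QS}$ has density proportional to $A^{-1-4/\gamma^2}$; see \cite[Section 2.3]{BGS}.

\subsection{Cells of SLE$_8$}

Whole-plane space-filling SLE$_8$, denoted by $\eta$, is constructed in \cite{IG4} from the flow lines of a whole-plane Gaussian free field (GFF) $\hh$. The field is taken modulo $2\pi\chi$, where $\chi=1/\sqrt2$. Under a conformal map $\phi$ it transforms as $\hh\circ\phi-\chi\arg\phi'$.

Fix $z\ne w$. If $\eta$ visits $z$ before $w$, the set which it fills in between is a closed Jordan domain, called a \textbf{cell}. Its boundary $\Gamma$ consists of the flow lines of angles $\pm\pi/2$ from $z$ and $w$, stopped where they merge. We call the two merging points \textbf{corners}, and we regard $\Gamma$ as marked by $z$, $w$ and the corners. Let $P_{z,w}$ be its law, restricted to the event that $z$ comes first. The following standard facts come from \cite[Theorems 1.2, 1.9, 1.11 and 1.16]{IG4}; see also \cite{DMS}.

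\begin{enumerate}[(C1)]
\item For open $W$, the event that $z$ comes first and $\Gamma\subset W$, and the curve $\Gamma$ on this event, are determined by $\hh|_W$. The rule which determines them commutes with changes of coordinates.
\item Given $\Gamma$ and the additive constant of the field along it, the fields on its two sides are independent GFFs with flow line boundary data. On each side, these data are a conformally covariant function of the marked domain. On the inside they do not depend on the corners, since the jump at a corner vanishes when $\kappa=8$.
\item Given $\Gamma$, the parts of $\eta$ on its two sides are independent. The inner part is chordal SLE$_8$ from $z$ to $w$. The law of the outer part is a conformally invariant function of the outer domain, marked also by $\infty$.
\end{enumerate}

We also use that each $\eta([s,t])$ is the closure of its interior, that every point is visited finitely often, and that a fixed point is a.s.\ visited once.

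\subsection{Interactions}

Let $\cO$ be a function of $\cD$ and also a function of $\cE$. We say that $(\cD,\cE)$ has \textbf{interaction $H$ across $\cO$} if its conditional law given $\cO$ is $H(\cD,\cE)$ times a product of two $\sigma$-finite measures. By disintegration, this property is preserved by each of the following operations.

\begin{enumerate}[(I1)]
\item Weighting the measure by a function of $\cD$ or by a function of $\cE$.
\item Adjoining to one side a variable sampled from a kernel which depends only on that side.
\item Adjoining to $\cO$, and hence to both sides, a function of one side.
\item Removing from all three a variable which is conditionally independent of everything else given the rest of $\cO$, and on which $H$ does not depend.
\end{enumerate}

\section{Conformal restriction for cells}\label{sec-restriction}

\subsection{Caps and determinants}

Let $B$ be a conformal annulus of finite modulus. An \textbf{inner cap} is a conformal disk $X\supset B$ obtained by attaching a compact set to the inner end of $B$. An \textbf{outer cap} $Y$ is defined likewise at the outer end, and comes with a marked point in $Y\setminus B$. Gluing $X$ and $Y$ along $B$ gives a sphere. Let $\phi$ map it conformally to $\C\cup\{\infty\}$, sending the marked point to $\infty$.

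For functions of $(X,Y)$, we write $F\equiv G$ if $F-G$ is a function of $X$ plus a function of $Y$. In that case $F$ and $G$ have the same \textbf{mixed difference}
\[
\Delta F=F(X,Y)-F(X,Y')-F(X',Y)+F(X',Y').
\]

Fix an analytic curve $S$ which goes around $B$, and a coordinate $re^{i\tau}$ near it in which it is the unit circle. Let $\la\cdot,\cdot\ra$ be the inner product of $L^2(S)$. Let $N_X$ and $N_Y$ be the Dirichlet-to-Neumann operators of the two sides of $S$, and put $N=N_X+N_Y$. Each of $N_X,N_Y$ differs from $|\partial_\tau|$ by a smoothing operator. We write $\det'$ for the zeta-regularized determinant with the constants removed. Ratios of such determinants are Fredholm determinants. Finally, $\phi'$ has winding number zero along $S$, so we can write $\log\phi'=s+i\theta$ there.

\begin{lem}\label{lem-det}
We have
\[
\Lambda^*(X\setminus B,Y\setminus B)\equiv-\log{\det}'N\equiv\frac1{12\pi}\la s,Ns\ra\equiv-\frac1{12\pi}\la\theta,N\theta\ra .
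\]
\end{lem}

\begin{proof}
\emph{Step 1: loops.} Remove a disk of radius $r$ around the marked point, leaving $Y_r$. The mass of the loops which hit both $S$ and a closed set $K$ disjoint from $S$ equals the increase in $\log\det(N_X+N_{Y_r})$ caused by imposing Dirichlet conditions on $K$ \cite{Dub,LeJan}. Every loop which hits both $X\setminus B$ and $Y\setminus B$ also hits $S$. By inclusion--exclusion, the mass of these loops is $-\log\det(N_X+N_{Y_r})$ plus three terms, each of which involves at most one cap.

As $r\to0$, the lowest eigenvalue of $N_X+N_{Y_r}$ is asymptotic to $1/\log(1/r)$, and the rest of the determinant tends to $\det'N$. This gives the first relation.

\emph{Step 2: Polyakov's formula.} Choose smooth conformal metrics on $X$ and on $Y$, each depending only on its own cap and equal to the coordinate metric near $S$. Together they give a smooth metric $e^{2\omega}|dz|^2$ on the sphere, with $\omega=-s$ on $S$. Let $\mathfrak d$ be the determinant of its Laplacian divided by its area. The gluing formula of \cite{BFK} gives $\log\mathfrak d\equiv\log\det'N$.

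Let $e^{2\omega_0}|dz|^2$ be the round metric. Polyakov's formula \cite{OPS}, followed by an integration by parts, gives
\[
-12\pi\log\mathfrak d=\lim_{T\to\infty}\int_{|z|<T}\big(|\nabla\omega|^2-|\nabla\omega_0|^2\big)+8\pi(\omega-\omega_0)(\infty)+\text{const}.
\]
Let $f_Y$ map $Y$ conformally to the outside of the unit circle, sending the marked point to $\infty$. Normalize $\phi$ so that $\phi/f_Y\to1$ there; this changes $s$ only by a constant. Then $(\omega-\omega_0)(\infty)$ depends only on $Y$.

Write $\omega=\omega^0+u$, where $u$ is the bounded harmonic extension of $-s$ to the two sides of $S$. On each side, $\omega^0$ vanishes on $S$ and has a Laplacian prescribed by that side, so it depends only on the corresponding cap. The functions $\omega^0$ and $u$ are orthogonal in the limit $T\to\infty$, and $u$ has energy $\la s,Ns\ra$. This gives the second relation.

\emph{Step 3: conjugation.} Let $f_X$ map $X$ conformally to the unit disk. Put $L=\log\phi'$, $L_X=\log f_X'$ and $L_Y=\log f_Y'$. The operators $M_X=N_X+i\partial_\tau$ and $M_Y=N_Y-i\partial_\tau$ are self-adjoint, and their sum is $N$. They annihilate boundary values of functions which are holomorphic inside and outside $S$, respectively. The functions $L-L_X$ and $L-L_Y$ are of these two types. Hence
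\[
\la s,Ns\ra+\la\theta,N\theta\ra=\la L,NL\ra=\la L_X,M_XL_X\ra+\la L_Y,M_YL_Y\ra\equiv0.\qedhere
\]
\end{proof}

\subsection{The anomaly of the field}

We now let the additive constant of $\hh$ be distributed according to Lebesgue measure. Let $\nu_{XY}$ be the law of the trace on $S$ of $\hh\circ\phi-\chi\arg\phi'$.

We also allow one of the caps to be a \emph{cell boundary}. This means that the corresponding end of $B$ is left uncapped and carries flow line boundary data, with a chosen additive constant. The field is then a GFF with these boundary data. In all cases $\nu_{XY}$ is Gaussian, with formal density proportional to
\[
\exp\Big(-\frac1{4\pi}\la g-\bar g,N(g-\bar g)\ra\Big)
\]
for a smooth mean $\bar g$. These measures are mutually absolutely continuous, by the Feldman--H\'ajek theorem.

\begin{lem}\label{lem-cross}
The cross ratio
\[
\varrho(X,X';Y,Y')=\frac{d\nu_{XY}}{d\nu_{XY'}}\Big/\frac{d\nu_{X'Y}}{d\nu_{X'Y'}}
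\]
depends neither on the trace $g$ nor on the curve $S$. If none of the four caps is a cell boundary, then it equals $\exp(\Delta\Lambda^*)$, where $\Lambda^*=\Lambda^*(X\setminus B,Y\setminus B)$.
\end{lem}

\begin{proof}
The mean extends harmonically to a neighborhood of $S$, and
\[
N\bar g=b_X+b_Y,\qquad b_X=N_X\bar g-\partial_r\bar g,\qquad b_Y=N_Y\bar g+\partial_r\bar g.
\]
If $Y$ is changed, the mean changes by a function which is harmonic inside $S$, with zero boundary values if $X$ is a cell boundary. So $b_X$ depends only on $X$, and likewise $b_Y$ depends only on $Y$. Therefore
\[
\frac{d\nu_{XY}}{d\nu_{XY'}}(g)=\text{const}\cdot\exp\Big(-\frac1{4\pi}\la g,(N_Y-N_{Y'})g\ra+\frac1{2\pi}\la g,b_Y-b_{Y'}\ra\Big),
\]
where only the constant depends on $X$. Thus $\varrho$ does not depend on $g$.

Suppose that $S'$ surrounds $S$. By the Markov property of the GFF, the law of the trace on $S'$ given the trace on $S$ depends only on the outer cap. So the cross ratio for the pair of traces equals the one for $S$. By the symmetric argument, it also equals the one for $S'$. Any two curves are surrounded by a third, so $\varrho$ does not depend on $S$.

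Without cell boundaries we have $\bar g=-\chi\theta$. The part of the log-density which does not involve $g$ is then
\[
\frac12\log{\det}'N-\frac{\chi^2}{4\pi}\la\theta,N\theta\ra\equiv-\frac{1-6\chi^2}{2}\Lambda^*=\Lambda^*,
\]
by Lemma~\ref{lem-det}.
\end{proof}

\subsection{The restriction formula}

Let $\ell\subset\C$ be a Jordan curve, and let $W$ be a complementary component which contains $z$ and $w$. If $W$ is bounded, let $f$ map it conformally to the unit disk with $f(z)=0$. Otherwise, let $f$ map it to the outside of the unit circle with $f(\infty)=\infty$. Let $P^W_{z,w}$ be the pullback under $f$ of $P_{f(z),f(w)}$, restricted to curves in $f(W)$. It depends only on $W$ as a marked Riemann surface.

\begin{prop}\label{prop-restriction}
On the event that $\Gamma\subset W$ and one of $\Gamma,\ell$ surrounds the other,
\[
P_{z,w}(d\Gamma)=e^{\Lambda^*(\Gamma,\ell)}\,F\,G\;P^W_{z,w}(d\Gamma).
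\]
Here $F>0$ is a conformally invariant function of $W$ decorated by $\Gamma$. The factor $G>0$ is a conformally invariant function of the side of $\Gamma$ which contains $\ell$, decorated by $\ell$ and the marked points. The point $\infty$ is marked in any domain which contains it. If $\Gamma$ surrounds $\ell$, then $G$ does not depend on the corners.
\end{prop}

\begin{proof}
Suppose that $W$ is bounded. Let $B$ be the annulus between $\Gamma$ and $\ell$. Then $X=W$ is an inner cap, and the outside $Y$ of $\Gamma$ is an outer cap. The outside of $f(\Gamma)$ is a second outer cap $Y_0$, which is determined by $(W,\Gamma)$.

Fix $S=f^{-1}(\{|\cdot|=r\})$, and work on the event that $\Gamma$ lies inside $S$. These events exhaust $\{\Gamma\subset W\}$ as $r\uparrow1$. Include in $\Gamma$ the additive constant of its boundary data. This only multiplies its law by counting measure on a coset of $2\pi\chi\mathbb Z$.

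By (C1) and the Markov property, the conditional law $K(g,d\Gamma)$ of $\Gamma$ given the trace $g$ on $S$ is the same for the two embeddings of $W$. Using (C2), we disintegrate the joint law of $(\Gamma,g)$ in two ways:
\begin{align*}
P_{z,w}(d\Gamma)\,\nu_{\Gamma Y}(dg)&=\nu_{XY}(dg)\,K(g,d\Gamma),\\
P^W_{z,w}(d\Gamma)\,\nu_{\Gamma Y_0}(dg)&=\nu_{XY_0}(dg)\,K(g,d\Gamma).
\end{align*}
Hence $dP_{z,w}/dP^W_{z,w}=\varrho(X,\Gamma;Y,Y_0)$. This does not depend on $S$, by Lemma~\ref{lem-cross}. It does not depend on the additive constant either, by invariance under adding constants to the field.

Map $B$ to a round annulus and fill in its two ends. This gives caps $X_*,Y_*$ which depend only on $B$. By the definition of $\varrho$,
\[
\varrho(X,\Gamma;Y,Y_0)=\varrho(X,X_*;Y,Y_0)\,\frac{\varrho(X_*,\Gamma;Y,Y_*)}{\varrho(X_*,\Gamma;Y_0,Y_*)}.
\]
The numerator of the fraction is of type $G$, and the denominator is of type $F$. By Lemma~\ref{lem-cross}, the first factor is the exponential of a signed sum of four loop masses. The one for $(X,Y)$ is $\Lambda^*(\Gamma,\ell)$, with a plus sign. Each of the other three contributes a factor of type $F$ or $G$.

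If $W$ is unbounded, exchange the roles of inner and outer caps. The cell boundary is then seen from the inside, so by (C2) the corners do not enter $G$.
\end{proof}

\section{The interaction formula}\label{sec-formula}

Write $\cM=\cM(\gamma)$, $\beta=1+4/\gamma^2-\alpha$ and $t=\Lambda^*(\Gamma_1,\Gamma_2)$.

\begin{proof}[Proof of \eqref{eq-interaction}]
The curves are parametrized by mass. So, up to a constant, $\mathbf P_{\gamma,\alpha}$ is obtained as follows.
\begin{itemize}
\item Take $\mathrm{QS}$ with five points $\infty,z_1,w_1,z_2,w_2$ marked according to $\mu_h$, weighted by $A^\beta e^{-A}$.
\item Sample $\Gamma_i$ from $P_{z_i,w_i}$, independently, and restrict to the event that $\Gamma_2$ surrounds $\Gamma_1$.
\item Sample each $\eta_i$ on both sides of $\Gamma_i$, as in (C3).
\end{itemize}
Until Step 4 we omit the last item, so the three surfaces carry no orders. The corners of $\Gamma_2$ are regarded as part of $\cE$ only.

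\emph{Step 1: an auxiliary loop.} The restriction of $m^O$ to the loops which go around $O$ is non-zero and $\sigma$-finite. By (L1), it is determined by $\cO$. Choose a positive function $q(\cO,\ell)$ which makes it a probability measure, and sample $\ell$ from this measure. Sample also a point on $\ell$ from normalized quantum length. Adjoin the loop and the point to all three surfaces. By (I4), we can remove them later.

\emph{Step 2: a measure with no interaction.} Start again from $\mathrm{QS}$ with five marked points, and sample $\ell$ from $m$, with a marked point as before. Let $W_1$ and $W_2$ be the inside and the outside of $\ell$, and require that $z_i,w_i\in W_i$. Sample $\Gamma_i$ from $P^{W_i}_{z_i,w_i}$, and require that $\Gamma_2$ surrounds $\ell$. Call the resulting measure $\mathbf M$.

Each $P^{W_i}_{z_i,w_i}$ depends only on the marked surface $W_i$. So by (L2), the decorated surfaces $W_1$ and $W_2$ are independent given their boundary length. Now $\cO$ is equivalent to the pair of decorated surfaces $(W_1\cap O,W_2\cap O)$. Likewise, $\cD$ is equivalent to $(W_1,W_2\cap O)$, and $\cE$ is equivalent to $(W_1\cap O,W_2)$. Thus the interaction under $\mathbf M$ is $1$.

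\emph{Step 3: comparison.} Apply (L1) to $\ell$, and Proposition~\ref{prop-restriction} to $\Gamma_1$ and $\Gamma_2$. The measure of Step 1 has density
\[
\text{const}\cdot A^\beta e^{-A}\,q\,F_1G_1F_2G_2\,
\exp\Big(\frac{\cM}{2}\Lambda^*(\ell,\Gamma_1\cup\Gamma_2)+\Lambda^*(\Gamma_1,\ell)+\Lambda^*(\Gamma_2,\ell)\Big)
\]
with respect to $\mathbf M$. The factors $q$, $F_1$ and $G_2$ are functions of $\cD$, while $F_2$ and $G_1$ are functions of $\cE$. Also $e^{-A}=e^{-\mu_h(D)}e^{-\mu_h(E\setminus O)}$.

Let $t_1$ be the mass of the Brownian loops which hit $\ell$ and $\Gamma_1$ but not $\Gamma_2$. These loops stay in $D$, so $t_1$ is a function of $\cD$ by conformal invariance. Define $t_2$ symmetrically; it is a function of $\cE$. Every loop which hits both $\Gamma_1$ and $\Gamma_2$ also hits $\ell$, so
\[
\Lambda^*(\Gamma_i,\ell)=t+t_i,\qquad\Lambda^*(\ell,\Gamma_1\cup\Gamma_2)=t+t_1+t_2.
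\]
By (I1), the interaction is $A^\beta e^{(\cM/2+2)t}$. It does not involve $\ell$, which we now remove.

\emph{Step 4: the curves.} By (C3), the parts of $\eta_1,\eta_2$ inside $\Gamma_1,\Gamma_2$, respectively, are sampled from kernels which depend only on $\cD$. The outer parts are sampled from kernels which depend only on $\cE$. We adjoin them by (I2). The order of $\eta_2$ on $O$ is now a function of the first side, and the order of $\eta_1$ on $O$ is a function of the second side. We adjoin both to $\cO$ by (I3). This produces the surfaces of Section~\ref{sec-exponent}.
\end{proof}

Let $\cD^+,\cE^+,\cO^+$ be the same surfaces, enriched by $(A,a,b,c,d)$ and by the actual times at which the curves visit their points. The numbers $b-a$ and $d-c$, and the times of $\eta_2$ in $D$ measured from $c$, are functions of $\cD$. The numbers $a,A-b,c,A-d$, and the times of $\eta_1$ in $E$ with the interval $[a,b]$ skipped, are functions of $\cE$. So (I3) gives the following.

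\begin{cor}\label{cor-times}
The pair $(\cD^+,\cE^+)$ has interaction \eqref{eq-interaction} across $\cO^+$.
\end{cor}

\section{The interaction is non-trivial}\label{sec-nontrivial}

The formula \eqref{eq-interaction} does not by itself rule out independence. For instance, $\cO$ might determine the conformal structure of the whole sphere, in which case $t$ would be a function of $\cO$. We therefore need a way to change the surface on either side of $O$ while keeping $\cO$ fixed.

\subsection{Two surgeries}

Under $\mathbf P_{\gamma,\alpha}$, mark four more points according to $\mu_h$. They define a cell $C_1$ of $\eta_1$ and a cell $C_2$ of $\eta_2$. Sample also a loop $\ell$ from $m$. We call these data a \textbf{site} if $\ell$ lies in the interior of both cells, and $C_1\cup C_2$ lies either strictly inside $\Gamma_1$ or strictly outside $\Gamma_2$.

To \textbf{twist} at a site, cut the surface along $\ell$ and weld the inner disk back after a uniformly random rotation. To \textbf{replace} at a site, weld in an independent quantum disk with the same boundary length instead. In both operations we keep $\partial C_i$ and the part of $\eta_i$ outside $C_i$, as curves on the surface outside $\ell$. We resample $\eta_i$ inside $C_i$ according to (C3).

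\begin{lem}\label{lem-surgery}
After either operation, the law of the configuration is absolutely continuous with respect to the original law. The same holds if we choose one site inside $\Gamma_1$ and one site outside $\Gamma_2$, and operate at one or both of them.
\end{lem}

\begin{proof}
Let $W$ be the outside of $\ell$. Drop the weight $A^\beta e^{-A}$, and sample each $\partial C_i$ from $P^W$ instead of $P$. By Proposition~\ref{prop-restriction}, this gives an equivalent measure. Under it, everything which we keep is sampled from kernels which depend only on the quantum surface $W$. In particular this applies to $\Gamma_1$, $\Gamma_2$ and the event that we have a site. By (L2) and (C3), both operations preserve the new measure.

The marked points of a second site lie in $W$. Its loop is sampled from $m$, whose null sets are preserved by conformal maps of $W$, by (L1). So each operation also preserves the null sets of the measure with two sites, and we can apply the operations in succession.
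\end{proof}

An operation inside $\Gamma_1$ does not change $\cE$, and an operation outside $\Gamma_2$ does not change $\cD$. A twist preserves areas, so for twists the same holds for $\cE^+$ and $\cD^+$. Operating at neither, one, or both of the sites gives four configurations. We write $\Delta$ for the mixed difference over them.

\subsection{A reflection argument}

\begin{prop}\label{prop-twist}
For twists, $\Delta t>0$ on a set of positive measure.
\end{prop}

\begin{proof}
\emph{Step 1: choice of the sites.} Embed the sphere so that $0$ and $1$ are two further points sampled from $\mu_h$. Let $V$ be the disk of radius $r$ around $i$, and let $V'$ be its mirror image in the real line.

Almost surely, each curve visits $i$ and $-i$ only once, so both points lie in the interiors of arbitrarily small cells. Hence, if $r$ is small, the following holds with positive probability. There is a non-empty open set of choices of all the marked points for which \eqref{eq-shield} holds, the first pair of cells lies inside $\Gamma_1$ and covers $V$, and the second pair lies outside $\Gamma_2$ and covers $V'$. By ``covers'' we mean that each of the two cells contains the disk.

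This event is independent of $h$, and $\mu_h$ charges every open set. So restricting to such marked points does not change the null sets of the law of $h$. Any loops $\ell\subset V$ and $\ell'\subset V'$ then complete the two sites.

View $h|_V$ and $h|_{V'}$ each modulo an additive constant. Their joint law is equivalent to the one for a whole-plane GFF \cite[Section 2.3]{BGS}. Since the closed disks are disjoint, it is also equivalent to the law for two independent GFFs. A twist depends only on the loop, the field near it modulo a constant, and the rotation.

\emph{Step 2: a formula for $\Delta t$.} The difference $t-\Lambda^*(\ell,\ell')$ is the mass of the loops which hit $\Gamma_1$ and $\Gamma_2$ and avoid at least one of $\ell,\ell'$. By inclusion--exclusion and conformal invariance, it is a signed sum of terms each of which is unaffected by one of the twists. Thus $\Delta t=\Delta\Lambda^*(\ell,\ell')$.

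Apply the first relation of Lemma~\ref{lem-det} to the annulus between $\ell$ and $\ell'$, with $S=\mathbb R\cup\{\infty\}$. The marked point of the outer cap plays no role in that relation. Let $N_0$ be the Dirichlet-to-Neumann operator of a half-plane. Let $N_1,N_2$ be those of the twisted upper and lower half-planes. Then
\[
\Delta t=\Phi(N_1,N_2):=\log\frac{\det'(N_1+N_0)\,\det'(N_0+N_2)}{\det'(2N_0)\,\det'(N_1+N_2)}.
\]
The function $\Phi$ is continuous for the trace norm of $N_0^{-1/2}(N_j-N_0)N_0^{-1/2}$, acting on functions of mean zero. This topology is separable. Reflection fixes $S$ pointwise. So by Step 1, the law of $(N_1,N_2)$ is equivalent to $\mathfrak n\otimes\mathfrak n$ for a single probability measure $\mathfrak n$.

\emph{Step 3: $N_1\ne N_0$ almost everywhere.} A function $g$ on $S$ extends holomorphically to the inner side exactly when its Dirichlet-to-Neumann image is $-i\partial_\tau g$. So if $N_1=N_0$, the identity map of $S$ extends to a conformal map from the twisted half-plane to the original one. By analytic continuation, this map is the identity outside $\ell$. Hence the rotation used in the twist is induced by a conformal automorphism of the inner disk.

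The rotations with this property form a closed subgroup of the circle. If this subgroup were the whole circle, quantum length would be invariant under a transitive group of M\"obius maps. It would then be absolutely continuous with respect to harmonic measure, whereas the boundary measure of a quantum disk is singular. So the subgroup is finite, and a uniform rotation a.s.\ avoids it.

\emph{Step 4: positivity.} Pick $\widetilde N\ne N_0$ in the support of $\mathfrak n$. Let $\lambda_j>0$ be the eigenvalues of $N_0^{-1/2}\widetilde NN_0^{-1/2}$. They are not all equal to $1$, so
\[
\Phi(\widetilde N,\widetilde N)=\sum_j\log\frac{(1+\lambda_j)^2}{4\lambda_j}>0.
\]
By continuity, $\Phi>0$ on a neighborhood of $(\widetilde N,\widetilde N)$. This neighborhood has positive $\mathfrak n\otimes\mathfrak n$-measure.
\end{proof}

\begin{cor}\label{cor-plus}
For any $\alpha$, the surfaces $\cD^+$ and $\cE^+$ are conditionally independent given $\cO^+$ if and only if $\gamma=\gamma_*$.
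\end{cor}

\begin{proof}
The area $A$ is a function of $\cO^+$. So if $\cM=-4$, independence follows from Corollary~\ref{cor-times}.

Conversely, independence implies that the logarithm of \eqref{eq-interaction} is a.e.\ equal to a function of $\cD^+$ plus a function of $\cE^+$. By Lemma~\ref{lem-surgery}, this identity holds a.e.\ for all four twisted configurations at once. Its mixed difference reads $(\cM+4)\Delta t=0$. By Proposition~\ref{prop-twist}, $\cM=-4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-interaction}]
We have proved \eqref{eq-interaction}, which equals $1$ when $(\gamma,\alpha)=(\gamma_*,\alpha_*)$. Conversely, suppose that $\cD$ and $\cE$ are independent given $\cO$. By (I3) and Corollary~\ref{cor-plus}, $\gamma=\gamma_*$. Then $\beta\log A$ is a.e.\ a function of $\cD$ plus a function of $\cE$.

Now use replacements instead of twists. They change the area by amounts $u$ and $v$. These are a.e.\ non-zero, since the area of a quantum disk with given boundary length has no atoms. By Lemma~\ref{lem-surgery},
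\[
0=\beta\,\Delta\log A=\beta\log\frac{A(A+u+v)}{(A+u)(A+v)}.
\]
The logarithm is non-zero because $uv\ne0$. So $\beta=0$, i.e., $\alpha=\alpha_*$.
\end{proof}

\section{From surfaces to permutons}\label{sec-permuton}

It remains to show that the restrictions of $\perm=\perm_\gamma$ carry the same information as the decorated surfaces. This is a local form of the reconstruction theorem of Borga and Gwynne \cite{BG}, and we follow their strategy. Recall from \cite[Section 2.5]{BGS} that $\eta_1(s)=\eta_2(s')$ for every $(s,s')\in\supp\perm$, and that the support meets every horizontal and vertical line. In particular, each chain lies over a single point of the sphere.

\begin{lem}\label{lem-chain}
Almost surely, for every $p\in\C$, any two points of $\supp\perm$ lying over $p$ are joined by a chain. Consequently, for a.e.\ $R$, the event that $R$ is shielded is a.s.\ equal to \eqref{eq-shield}.
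\end{lem}

\begin{proof}
Take a maximal set of points over $p$ which are joined by chains. Let $T_1$ be its set of abscissae and $T_2$ its set of ordinates. Surround each time in $T_j$ by a short interval which contains no other visit of $\eta_j$ to $p$, and whose endpoints are hitting times of rational points. Let $U_j$ be the union of the corresponding cells.

If $U_1\setminus U_2$ accumulated at $p$, it would have positive mass in every neighborhood of $p$. The support would then contain a point with abscissa in $T_1$ and ordinate outside $T_2$, contrary to maximality. By symmetry, $U_1$ and $U_2$ agree near $p$.

Suppose that they are not neighborhoods of $p$. Then their common boundary separates small disks around $p$, so it contains an arc of the boundary of one of the cells of $\eta_1$. All but finitely many points of this arc are visited more than once by $\eta_2$, since they lie on $\partial U_2$. However, the countably many cells of $\eta_1$ between rational points are independent of $\eta_2$. So a.s.\ the points which $\eta_2$ visits only once are dense in the boundary of each of them. This is a contradiction.

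Thus $U_1$ and $U_2$ are neighborhoods of $p$. Around each of its visits to $p$, a curve fills open sets arbitrarily close to $p$. So $T_1$ and $T_2$ contain all the visits to $p$.
\end{proof}

We use one more published result. Divide $\eta_1$ into $k$ cells of mass $1/k$, and run simple random walk on their adjacency graph. As $k\to\infty$, its conditional law given $(h,\eta_1)$ converges in probability to that of Brownian motion modulo time parametrization, locally uniformly in the starting point. This is the invariance principle of Gwynne, Miller and Sheffield \cite{GMS1,GMS2}, in the form for arbitrary $(\gamma,\kappa)$ used in \cite{BG}.

\begin{lem}\label{lem-dictionary}
On the event \eqref{eq-shield}, the data $(\mathsf X,\mathsf Z)$, $(\mathsf Y,\mathsf Z)$ and $\mathsf Z$ determine, and are determined by, the surfaces $\cD^+$, $\cE^+$ and $\cO^+$, respectively, taken modulo reflection.
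\end{lem}

\begin{proof}
Let $W$ be $D$, $E\setminus\{\infty\}$ or $O$, and let $\perm'$ be the corresponding restriction of $\perm$. Since $\mu_h(\partial W)=0$, the surface determines $\perm'$.

For the converse, call an abscissa or ordinate \emph{full} if the corresponding marginal of $\perm'$ is Lebesgue measure near it. Near a full coordinate, the supports of $\perm$ and $\perm'$ agree. A point of $\C$ belongs to $W$ exactly when all of its visit times are full. By Lemma~\ref{lem-chain}, the points of $W$ therefore correspond to the chain classes of $\supp\perm'$ in $(0,1)^2$ whose coordinates are all full. So $\perm'$ determines the sets $\eta_j^{-1}(W)$ and the identifications between their elements. It thus determines $W$ as a topological space, together with the two curves and the measure.

Take two conditionally independent copies of the configuration given $\perm'$. By the previous paragraph, there is a homeomorphism between the two copies of $W$ which respects the curves and their times. It maps the walk on the cells of one copy to the walk on the cells of the other. By the invariance principle, it maps Brownian motion to time-changed Brownian motion. Hence it is conformal or anticonformal. It preserves the area measure, which determines the field \cite{BSS}.

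Finally, the marked points can be read from the curves in $O$. For instance, $\eta_1(a)$ is the limit of $\eta_1(s)$ as $s\uparrow a$ in $\eta_1^{-1}(O)$. The corners of $\Gamma_1$ separate the arc approached before time $a$ from the arc approached after time $b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The measure $\mathbf P_{\gamma,0}$ is finite. Given $A$ and the rectangle, and after rescaling, it is the law of the unit area configuration conditioned on the rectangle being shielded. This law is invariant under reflection. So the orientation of $O$ is a fair coin, independent of the unoriented data, and revealing it does not affect conditional independence.

By Lemma~\ref{lem-dictionary}, $\perm_\gamma$ is therefore Markov exactly when $\cD^+$ and $\cE^+$ are conditionally independent given $\cO^+$. We conclude by Corollary~\ref{cor-plus}.
\end{proof}

\section{Open problems}

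The hypothesis on conditional laws in Corollary~\ref{cor-meander} says that the microscopic structure of $\mathsf Z_n$ carries no extra macroscopic information. It should fail for models with an additional massless height function, such as the fully packed models with central charge $-3$ discussed in \cite[Section 6.5]{BGS}. So its proof would have to use something specific to meanders.

\begin{prob}
Show that every subsequential limit of uniform meandric permutations is Markov.
\end{prob}

\begin{prob}
Which further axioms, together with re-rooting invariance and the Markov property, characterize the meandric permuton among all random permutons?
\end{prob}

\end{document}
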